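\documentclass[12pt, a4paper]{amsart}

\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{microtype}

\newcommand{\abs}[1]{\mathopen\lvert#1\mathclose\rvert}
\newcommand{\norm}[1]{\mathopen\lVert#1\mathclose\rVert}
\newcommand{\Nset}{{\mathbb N}}
\newcommand{\Zset}{{\mathbb Z}}
\newcommand{\Qset}{{\mathbb Q}}
\newcommand{\Rset}{{\mathbb R}}
\newcommand{\Sp}{{\mathbb S}}
\newcommand{\Tset}{{\mathbb T}}
\newcommand{\CP}{{\mathbb C}P^\infty}
\newcommand{\tN}{\widetilde{N}}
\newcommand{\Erel}{E_{\mathrm{rel}}}
\newcommand{\st}{\;:\;}
\newcommand{\cob}{\mathrm{d}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

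\numberwithin{equation}{section}

\title[Weak approximation by smooth Sobolev maps]{Weak approximation by smooth Sobolev maps with values into three-dimensional manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
We determine, for every closed three-dimensional manifold \(N\) and every integer \(p < m\), whether smooth maps are sequentially weakly dense in \(W^{1, p}(B^m; N)\).
When \(\pi_2(N)\) is not trivial, the answer is governed by the growth of the fundamental group if \(p \ge 4\) and by the amenability of the prime summands if \(p = 2\).
In particular, the weak density fails for every integer \(p \ge 2\) when \(N\) is the connected sum of two tori.
The counterexamples use the fundamental group to give distinct labels to the topological singularities.
\end{abstract}

\maketitle

\section{Introduction and statement of the results}

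Let \(N\) be a closed connected Riemannian manifold, isometrically embedded in \(\Rset^\nu\), and let \(B^m \subset \Rset^m\) be the unit ball.
We consider the space
\[
 W^{1, p}(B^m; N) = \bigl\{ u \in W^{1, p}(B^m; \Rset^\nu) \st u(x) \in N \text{ for almost every \(x\)} \bigr\}.
\]
Its elements are the configurations of finite energy in the theory of harmonic maps and in models of ordered media.

Smooth maps are strongly dense in this space when \(p \ge m\) \cite{SchoenUhlenbeck}.
When \(1 \le p < m\), they are strongly dense exactly when \(\pi_{\lfloor p \rfloor}(N)\) is trivial \cite{Bethuel1991,HangLinII}.
Failing this, one looks for a \emph{weak approximation} of a given map \(u\), that is, a sequence of maps \(u_\ell \in C^\infty(\overline{B^m}; N)\) that converges in measure to \(u\) and is bounded in \(W^{1, p}\).
Nothing is gained in this way unless \(p\) is an integer \cite{Bethuel1991}.
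For integer exponents, it was conjectured that a weak approximation always exists \cite{Bethuel1991,HangLinII}.
The conjecture was supported by the work of Pakzad and Rivi\`ere \cite{PakzadRiviere} on the case \(p = 2\), and by the following result of Bethuel \cite{Bethuel1991} and Haj\l asz \cite{Hajlasz}:

\begin{theorem}
\label{theoremHajlasz}
If \(p \ge 1\) is an integer and \(N\) is \((p - 1)\)-connected, then every map in \(W^{1, p}(B^m; N)\) has a weak approximation.
\end{theorem}

Obstructions of analytical nature have been discovered since then.
For complete noncompact targets, Bousquet, Ponce and Van Schaftingen \cite{BPVS2018} proved that even the weak approximation by bounded maps requires a geometric condition, the trimming property.
For closed targets, the first counterexample is due to Bethuel \cite{Bethuel2020}, and further ones to Detaille and Van Schaftingen \cite{DVS}:

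\begin{theorem}
\label{theoremKnown}
Let \(m > p\). Some map in \(W^{1, p}(B^m; N)\) has no weak approximation when \(N = \Sp^{2n}\) and \(p = 4n - 1\), and when \(N = \Tset^{p + 1} \mathbin{\#} \Tset^{p + 1}\) and \(p \ge 2\).
\end{theorem}

Canevari and Orlandi \cite{CanevariOrlandi} have described the maps that have a weak approximation, when \(m = p + 1\) and \(\pi_1(N)\) acts trivially on \(\pi_p(N)\).
The problem that remains is to find, for a given target, the exponents at which the conjecture fails.

\begin{definition}
An integer \(p \ge 1\) is \emph{exceptional} for \(N\) in dimension \(m > p\) whenever some map in \(W^{1, p}(B^m; N)\) has no weak approximation.
\end{definition}

Our main result solves this problem for all three-dimensional targets.

\begin{theorem}
\label{theoremMain}
Let \(N\) be a closed connected manifold of dimension \(3\) and let \(p \in \{1, \dotsc, m - 1\}\).
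Then \(p\) is exceptional for \(N\) in dimension \(m\) if and only if \(\pi_2(N)\) is not trivial and one of the following holds:
\begin{enumerate}
\item[\((i)\)] \(p = 2\) and \(N\) is finitely covered by a connected sum in which one summand is a torus bundle over the circle,
\item[\((ii)\)] \(p = 3\),
\item[\((iii)\)] \(p \ge 4\) and \(N\) is not finitely covered by \(\Sp^2 \times \Sp^1\).
\end{enumerate}
\end{theorem}

The set of exceptional exponents is thus one of
\[
 \emptyset, \qquad \{3\}, \qquad \{3, 4, 5, \dotsc\}, \qquad \{2, 3, 4, \dotsc\},
\]
and these occur for \(\Sp^3\), for \(\Sp^2 \times \Sp^1\), for \((\Sp^2 \times \Sp^1) \mathbin{\#} (\Sp^2 \times \Sp^1)\) and for \(\Tset^3 \mathbin{\#} \Tset^3\), respectively.
For an orientable manifold, the condition in \((i)\) means that some aspherical prime summand has an amenable fundamental group, or equivalently that it has Euclidean, Nil or Sol geometry.
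The Euclidean case is essentially that of Theorem~\ref{theoremKnown}; the other two geometries contain no three-dimensional flat and require another mechanism.

Each target in Theorem~\ref{theoremKnown} comes with a single exponent, and to our knowledge no closed manifold was known to have infinitely many exceptional exponents.
This turns out to be a common phenomenon in every dimension:

\begin{theorem}
\label{theoremGrowth}
Let \(n \ge 3\) and let \(M\) be a closed connected manifold of dimension \(n\) whose fundamental group is not virtually nilpotent.
If \(N\) is finitely covered by \(M \mathbin{\#} (\Sp^2 \times \Sp^{n - 2})\), then every integer \(p \ge 3\) is exceptional for \(N\) in every dimension \(m > p\).
\end{theorem}

A weak approximation has to join the singularities of a map by tubes that carry homotopy classes.
In Bethuel's example, \(k\) singularities can share a tube at a cost \(k^{p/(p + 1)}\) per unit length, with \(p = 3\).
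This power is critical for branched transportation, so that all length scales contribute equally.
For iterated Whitehead products of two-dimensional spheres, the sharing is much cheaper.
To prove Theorem~\ref{theoremGrowth}, we start from a periodic array of Whitehead products as in \cite{DVS}, and we move the factors by deck transformations so that no two singularities have the same class.
An estimate on linked pairs (Lemma~\ref{lemmaLinking}) shows that this restores the critical power for every \(p \ge 3\).
That estimate is a relative of the \(4/3\) laws for the Hopf invariant \cite{Riviere} and for the crossing number \cite{BuckSimon}.
For \(p = 2\), we let a plane oscillate between parallel positions at many nested scales, in the spirit of Laakso's graphs \cite{Laakso}, while keeping it conformally parametrized.

Both counterexamples rely on the lower bound of Section~\ref{sectionLower}, and are given in Sections~\ref{sectionGrowth} and~\ref{sectionDirichlet}.
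The positive results are proved in Section~\ref{sectionPositive} by the classical removal of singularities \cite{Bethuel1990,PakzadRiviere}, written with cochains.

\section{A lower bound for the relaxed energy}
\label{sectionLower}

From now on, \(p \ge 2\) is an integer and \(\tN\) is the universal covering of \(N\), with the lifted metric.
A continuous map \(f\) from an oriented \(p\)-sphere into \(\tN\) defines a class \([f] \in \pi_p(\tN)\), regardless of base points.
For \(\xi \in \pi_p(\tN)\), we set
\[
 \norm{\xi} = \inf \Bigl\{ \int_{\Sp^p} \abs{Df}^p \st f : \Sp^p \to \tN \text{ is Lipschitz and } [f] = \xi \Bigr\}.
\]
We use two standard facts.
First, maps of small energy are homotopic to a constant \cite{White}, so \(\norm{\xi} \ge c > 0\) when \(\xi \ne 0\).
Second, one can add the class \(\xi\) to a Lipschitz map on a \(p\)-dimensional domain by changing it in an arbitrarily small disk, with an increase of energy of at most \(\norm{\xi} + \epsilon\).
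For this, one inserts a rescaled representative of \(\xi\) and joins it to the given map along a path with a logarithmic parametrization, as in Lemma~2.4 in \cite{BPVS2018}.
In particular, \(\norm{\cdot}\) is subadditive.

Given a cube \(Q\) and \(u \in W^{1, p}(Q; N)\), we write \(E(u) = \int_Q \abs{Du}^p\).
The \emph{relaxed energy} \(\Erel(u)\) is the infimum of \(\liminf_{\ell \to \infty} E(u_\ell)\) over all sequences of smooth maps \(u_\ell : Q \to N\) that converge in measure to \(u\).
Since cubes and balls are bi-Lipschitz equivalent and Lipschitz maps are strong limits of smooth ones, we may work on cubes.

\begin{lemma}
\label{lemmaUniform}
If the ratio \(\Erel(u)/E(u)\) is unbounded among the nonconstant maps \(u \in W^{1, p}(Q; N)\) on cubes \(Q \subset \Rset^{p + 1}\), then \(p\) is exceptional for \(N\) in every dimension \(m > p\).
\end{lemma}

\begin{proof}
The ratio is invariant under dilations.
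By Theorem~9.6 in \cite{HangLinIII} (see also Theorem~1.2 in \cite{MonteilVanSchaftingen}), it is bounded if every map in \(W^{1, p}(B^{p + 1}; N)\) has a weak approximation.
Hence \(p\) is exceptional in dimension \(p + 1\).
By Fubini's theorem and Fatou's lemma, a counterexample remains one after the addition of dummy variables.
\end{proof}

For a cube \(Q \subset \Rset^{p + 1}\), let \(\mathcal{R}(Q)\) be the set of maps \(u : Q \to \tN\) of finite energy that are locally Lipschitz outside a finite singular set.
By \(\Erel(u)\) we then mean the relaxed energy of the projection of \(u\) to \(N\).
A \emph{box} is a product of \(p + 1\) compact intervals.
We first record the homotopy classes that a weak approximation carries through the faces of a grid; see \cite{HangLinII,CanevariOrlandi} for related constructions.

\begin{lemma}
\label{lemmaFlux}
Let \(u \in \mathcal{R}(Q)\) and \(\Lambda > \Erel(u)\).
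For every small \(\delta > 0\), there exist a cubical grid of side \(\delta\), whose \(p\)-faces avoid the singular set, and classes \(S(F) \in \pi_p(\tN)\) attached to the oriented \(p\)-faces \(F\) of its cubes in \(Q\), such that
\[
 \delta \sum_F \norm{S(F)} \le C \bigl(\Lambda + E(u)\bigr)
 \quad \text{and} \quad
 \sum_{F \subset \partial P} S(F) = [u \vert_{\partial P}]
\]
for every box \(P \subset Q\) which is a union of cubes of the grid.
The constant \(C\) depends only on \(p\) and \(N\).
\end{lemma}

\begin{proof}
Take smooth maps \(u_\ell : Q \to N\) with \(E(u_\ell) \le \Lambda\) that converge in \(L^p\) to the projection of \(u\).
For a translate of the grid \(\delta \Zset^{p + 1}\), let \(K^i\) be the union of the \(i\)-faces of its cubes contained in \(Q\), and set
\[
 e(v) = \delta \int_{K^p} \abs{Dv}^p + \delta^2 \int_{K^{p - 1}} \abs{Dv}^p.
\]
The mean of \(e(v)\) over all translates is at most \(C E(v)\).
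By Fatou's lemma, we can choose a translate and a subsequence such that \(K^p\) avoids the singular set, \(e(u) + e(u_\ell) \le C(\Lambda + E(u))\), and \((u_\ell)_{\ell \in \Nset}\) converges in \(L^p(K^{p - 1})\).
By the Morrey embedding, the convergence on \(K^{p - 1}\) is uniform.
As \(K^{p - 1}\) is connected, the maps \(u_\ell\) have liftings \(\tilde u_\ell : Q \to \tN\) that converge uniformly to \(u\) on \(K^{p - 1}\).

Fix a large \(\ell\).
Let \(S(F)\) be the class of the map on \(\partial(F \times [0, \delta])\) given by \(\tilde u_\ell\) on \(F \times \{0\}\), by \(u\) on \(F \times \{\delta\}\), and by the shortest geodesics between them on \(\partial F \times [0, \delta]\).
Then
\[
 \norm{S(F)} \le C \int_F \bigl(\abs{Du}^p + \abs{Du_\ell}^p\bigr) + C \delta \int_{\partial F} \bigl(\abs{Du}^p + \abs{Du_\ell}^p\bigr) + o(1)
\]
as \(\ell \to \infty\), which gives the estimate.
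The sum of the classes \(S(F)\) over \(\partial P\) is \([u \vert_{\partial P}] - [\tilde u_\ell \vert_{\partial P}]\), and the last class vanishes because \(\tilde u_\ell\) is continuous on \(P\).
\end{proof}

We now give a condition under which \(k\) families of cubes contribute separately to the relaxed energy, even though they overlap.
The idea is that each family needs bubbles of its own size.
We denote by \(r(R)\) half the side of a cube \(R\), and by \(\lambda R\) the concentric cube dilated by \(\lambda\).
A box \(P\) is \emph{adapted} to \(R\) if \(\frac{1}{4} R \subset P \subset \frac{1}{2} R\) and \(\partial P\) avoids the singular set.

\begin{proposition}
\label{propositionLower}
Let \(u \in \mathcal{R}(Q)\), \(C_0 > 0\) and \(k \ge 1\).
For \(j \in \{1, \dotsc, k\}\), let \(\mathcal{Q}_j\) be a finite family of cubes in \(Q\) with disjoint interiors, and let \(a_j, A_j > 0\) satisfy \(k A_i \le a_j\) whenever \(i < j\).
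Assume that for every \(R \in \mathcal{Q}_j\) there is a subadditive function \(V_R : \pi_p(\tN) \to [0, \infty)\) such that
\begin{enumerate}
\item[\((i)\)] \(V_R(\xi) \le C_0 \norm{\xi}\) for every \(\xi\),
\item[\((ii)\)] \(V_R(\xi) \le \norm{\xi}/k\) when \(\norm{\xi} \le a_j\),
\item[\((iii)\)] \(V_R([u \vert_{\partial P}]) \ge A_j\) for every box \(P\) adapted to \(R\).
\end{enumerate}
Then, for a constant \(C\) depending only on \(p\), \(N\) and \(C_0\),
\[
 \sum_{j = 1}^k \sum_{R \in \mathcal{Q}_j} A_j \, r(R) \le C \bigl(\Erel(u) + E(u)\bigr).
\]
\end{proposition}

\begin{proof}
We may assume that \(\Erel(u) < \infty\), and we apply Lemma~\ref{lemmaFlux} with \(\delta\) much smaller than all the cubes.
Let \(\chi_j\) be the characteristic function of \((a_j, k A_j]\); these intervals are pairwise disjoint.
If \(P\) is a union of cubes of the grid and is adapted to \(R \in \mathcal{Q}_j\), then
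\begin{equation}
\label{eqOneBox}
 A_j \le \sum_{F \subset \partial P} \Bigl(C_0 \chi_j(\norm{S(F)}) + \frac{1}{k}\Bigr) \norm{S(F)}.
\end{equation}
This is clear if \(\norm{S(F)} > k A_j\) for some face of \(\partial P\).
Otherwise, it follows from \(A_j \le \sum_{F \subset \partial P} V_R(S(F))\) and from \((i)\) and \((ii)\).
Each cube \(R\) has at least \(r(R)/(8\delta)\) such boxes with disjoint boundaries.
Adding \eqref{eqOneBox} over these boxes, over \(R \in \mathcal{Q}_j\) and over \(j\), we get
\[
 \frac{1}{8} \sum_{j = 1}^k \sum_{R \in \mathcal{Q}_j} A_j \, r(R) \le (C_0 + 1) \, \delta \sum_F \norm{S(F)},
\]
and the conclusion follows from Lemma~\ref{lemmaFlux}.
\end{proof}

\section{Proof of Theorem~\ref{theoremGrowth}}
\label{sectionGrowth}

In this section \(p \ge 3\), and \(*\) denotes a base point of \(\Sp^2\).
We begin with an estimate in which the target manifold plays no role.

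\begin{lemma}
\label{lemmaLinking}
Let \(f_g : \Rset^p \to \Sp^2\) and \(\varphi_h : \Rset^p \to [0, 1]\) be two finite families of locally Lipschitz maps such that all the sets \(\{f_g \ne *\}\) and \(\{\varphi_h > 0\}\) are pairwise disjoint.
Assume that \(\abs{Df_g} \le e\) and \(\abs{D\varphi_h} \le e\) for some \(e \in L^p(\Rset^p)\).
Say that the pair \((g, h)\) is \emph{linked} if \(f_g\) has a nonzero degree on a singular disk whose boundary lies in \(O_h = \{\varphi_h > 1/2\}\).
Then the number of linked pairs is at most
\[
 C \Bigl(\int_{\Rset^p} e^p\Bigr)^{1 + \frac{1}{p}},
\]
where \(C\) depends only on \(p\).
\end{lemma}

\begin{proof}
Set \(q = p - 1/2\).
By disjointness, we have \(\sum_g \abs{Df_g}^2 \le e^2\) and \(\sum_h \abs{D\varphi_h}^q \le e^q\) almost everywhere.
For a dyadic cube \(Q\) of side \(\ell\), let
\[
 \lambda_Q = \Bigl(\ell^{q - p} \int_{30 Q} e^q\Bigr)^{\frac{1}{q}}
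 \quad \text{and} \quad
 \mu_Q = \ell^{2 - p} \int_{30 Q} \sum_g \abs{Df_g}^2.
\]
We say that \(h\) is \emph{active} at \(Q\) if \(O_h\) contains a path from \(Q\) to the complement of \(4Q\), and we denote by \(n_Q\) the number of such indices.

We first claim that
\begin{equation}
\label{eqLocal}
 n_Q \, \mu_Q \le C \lambda_Q^{p + 1}.
\end{equation}
By scaling we may assume that \(Q = [-1/2, 1/2]^p\).
For \(1 < t < 2\), the surface \(\Sigma_t = \partial [-t, t]^p\) meets \(O_h\) for every active \(h\).
Suppose that \(n_Q \ge 2\).
Choose \(t\) such that \(\sum_h \int_{\Sigma_t} \abs{D\varphi_h}^q \le C \lambda_Q^q\), and points \(x_h \in \Sigma_t \cap O_h\).
At least half of these points lie within a distance \(\rho = C n_Q^{-1/(p - 1)}\) of another one, at which \(\varphi_h\) vanishes.
Since \(q > p - 1\), the Morrey inequality on \(\Sigma_t\) gives \(\int_{\Sigma_t} \abs{D\varphi_h}^q \ge c \rho^{p - 1 - q}\) for these indices.
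Adding, we obtain \(n_Q \le C \lambda_Q^{p - 1}\).
As \(\mu_Q \le C \lambda_Q^2\) by H\"older's inequality, this proves \eqref{eqLocal} unless \(n_Q = 1\) and \(\lambda_Q\) is small.

In the latter case, let \(h\) be the active index.
By the Morrey inequality, \(\varphi_h > 1/4\) on \(\Sigma_t\) for a set of values of \(t\) of measure at least \(1/2\).
The Sobolev--Poincar\'e inequality applied to \((1/4 - \varphi_h)_+\), whose exponent is \(pq/(p - q) = 2pq\), shows that \(\abs{\{\varphi_h = 0\} \cap 30 Q} \le C \lambda_Q^{2pq}\).
All the derivatives \(Df_g\) vanish outside \(\{\varphi_h = 0\}\), and thus
\[
 \mu_Q \le C \lambda_Q^{2 + 2p(q - 2)} = C \lambda_Q^{2 + p(2p - 5)} \le C \lambda_Q^{p + 1}.
\]
This completes the proof of \eqref{eqLocal}.

We next claim that
\begin{equation}
\label{eqSum}
 \sum_Q \lambda_Q^{p + 1} \le C \norm{e}_{L^p}^{p + 1}.
\end{equation}
Let \(W^q\) be the Hardy--Littlewood maximal function of \(e^q\), so that \(\norm{W}_{L^p} \le C \norm{e}_{L^p}\) and \(\lambda_Q \le C \ell \, W\) on \(Q\).
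Summing a geometric series, we have for every \(t > 0\)
\[
 \#\{Q \st \lambda_Q > t\} = \int_{\Rset^p} \sum_{\substack{Q \ni x\\ \lambda_Q > t}} \frac{1}{\abs{Q}} \, dx \le \frac{C}{t^p} \int_{\Rset^p} W^p.
\]
Since \(\lambda_Q \le C \norm{e}_{L^p}\), an integration with respect to \(t\) gives \eqref{eqSum}.

We now pick independent, uniformly distributed points \(z_Q \in Q\).
Let \(\mathcal{T}_Q\) be the family of triangles whose vertices are points \(z_{Q'}\), where the dyadic cubes \(Q' \subset 30 Q\) have side \(\ell\) or \(2\ell\).
A triangle with a repeated vertex has no area.
In any other triangle, the point with given barycentric coordinates has a density bounded by \((3/\ell)^p\), since one of the coordinates is at least \(1/3\).
Hence the expectation of \(\sum_g \sum_{T \in \mathcal{T}_Q} \int_T \abs{Df_g}^2\) is at most \(C \mu_Q\).
By \eqref{eqLocal} and \eqref{eqSum}, the points can be chosen so that
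\begin{equation}
\label{eqTriangles}
 \sum_{g, h} \; \sum_{\substack{Q\\ h \text{ active at } Q}} \; \sum_{T \in \mathcal{T}_Q} \mathcal{H}^2(f_g(T)) \le C \norm{e}_{L^p}^{p + 1}.
\end{equation}

It remains to show that each linked pair contributes at least \(4\pi\) to this sum.
Let \(\gamma\) be a loop in \(O_h\) that bounds a disk on which \(f_g\) has a nonzero degree.
The degree is the same on every singular \(2\)-chain with boundary \(\gamma\).
Let \(\ell_0\) be the largest power of \(2\) such that the diameter of \(\gamma\) in the maximum norm exceeds \(4 \ell_0\).
Then \(h\) is active at every dyadic cube of side \(\ell \le \ell_0\) that meets \(\gamma\).

Take a very small power \(\ell_1\) of \(2\), and points \(x_i\) that cut \(\gamma\) into arcs of diameter less than \(\ell_1\).
For dyadic \(\ell \in [\ell_1, \ell_0]\), let \(\gamma_\ell\) be the closed polygon whose \(i\)th vertex is \(z_Q\), where \(Q\) is the dyadic cube of side \(\ell\) containing \(x_i\).
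The loops \(\gamma\) and \(\gamma_{\ell_1}\) are homotopic in \(O_h\), where \(f_g = *\).
Joining corresponding vertices, we see that \(\gamma_\ell - \gamma_{2\ell}\) bounds a sum of triangles from families \(\mathcal{T}_Q\), where \(Q\) has side \(\ell\) and meets \(\gamma\).
So does \(\gamma_{\ell_0}\), with \(\ell = \ell_0\), by coning from one vertex.
Since the degree is not zero, the images by \(f_g\) of all these triangles cover \(\Sp^2 \setminus \{*\}\), as desired.
\end{proof}

We now place ourselves under the assumptions of Theorem~\ref{theoremGrowth} and set \(\Gamma = \pi_1(M)\), which acts on \(\tN\) by deck transformations.
There is a Lipschitz map from \(M \mathbin{\#} (\Sp^2 \times \Sp^{n - 2})\) to \(M \vee \Sp^2\), obtained by collapsing the neck and projecting on the factor \(\Sp^2\).
It lifts to a \(\Gamma\)-equivariant map from \(\tN\) to the universal covering of \(M\) with one sphere \(S_g\) attached for each \(g \in \Gamma\).
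We compose this lifting with the collapse onto \(S_g\), and with a cutoff function equal to \(1\) on \(S_g\).
We obtain in this way uniformly Lipschitz maps
\[
 \kappa_g : \tN \to \Sp^2 \quad \text{and} \quad \psi_g : \tN \to [0, 1]
\]
such that the sets \(\{\psi_g > 0\}\) are pairwise disjoint and \(\{\kappa_g \ne *\} \subset \{\psi_g = 1\}\).
A lifting of the factor \(\Sp^2\) gives a class \(\alpha \in \pi_2(\tN)\) such that \(\kappa_g\) has degree \(1\) on \(g \alpha\) and degree \(0\) on \(g' \alpha\) for \(g' \ne g\).

Let \(Y = \Sp^2 \vee \Sp^2\).
By Hilton's theorem \cite{Hilton}, there exists \(\beta \in \pi_{p - 1}(Y)\) of infinite order.
Fix \(s \in \Gamma \setminus \{1\}\).
For \(h \in \Gamma\), let \(\beta_h \in \pi_{p - 1}(\tN)\) be the image of \(\beta\) by the map \(Y \to \tN\) defined by \(h \alpha\) and \(h s \alpha\); thus \(\beta_h = h \beta_1\).
Two finite subsets \(I, J \subset \Gamma\) are \emph{admissible} if all the sets \(\{g\}\), \(g \in I\), and \(\{h, hs\}\), \(h \in J\), are pairwise disjoint.
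For \((g, h) \in I \times J\), the map \((\kappa_g, \kappa_h, \kappa_{hs})\) then takes its values into \(\Sp^2 \vee Y \subset \CP \vee Y\), and induces a homomorphism
\[
 \omega_{g, h} : \pi_p(\tN) \to \pi_p(\CP \vee Y)/\pi_p(Y).
\]
We define the subadditive function
\[
 \mathcal{L}(\xi) = \#\{(g, h) \in I \times J \st \omega_{g, h}(\xi) \ne 0\}.
\]

\begin{lemma}
\label{lemmaWhitehead}
Let \(I, J\) be admissible.
\begin{enumerate}
\item[\((i)\)] For every \(Z \subset I \times J\), the sum of Whitehead products \(\xi = \sum_{(g, h) \in Z} [g \alpha, \beta_h]\) satisfies \(\mathcal{L}(\xi) = \# Z\).
\item[\((ii)\)] For every \(\xi \in \pi_p(\tN)\), we have \(\mathcal{L}(\xi) \le C \norm{\xi}^{1 + 1/p}\), where \(C\) does not depend on \(I\) and \(J\).
\end{enumerate}
\end{lemma}

\begin{proof}
Maps between wedges of two-dimensional spheres are determined up to homotopy by their action in homology.
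Hence, for \((g', h') \in I \times J\), the homomorphism \(\omega_{g, h}\) sends \([g' \alpha, \beta_{h'}]\) to \(0\) if \((g', h') \ne (g, h)\), and otherwise to the class of \([\iota, \beta]\), where \(\iota\) generates \(\pi_2(\CP)\).
This product is killed by the retraction onto \(Y\), so \((i)\) holds provided that \([\iota, \beta] \ne 0\).
The algebra \(H_*(\Omega(\CP \vee Y); \Qset)\) is the free product of \(H_*(\Omega \CP; \Qset)\) and \(H_*(\Omega Y; \Qset)\).
By the Milnor--Moore theorem, \(\iota\) and \(\beta\) define nonzero elements of positive degree in these two factors; see \cite{FHT}.
Their graded commutator, which is up to a sign the image of \([\iota, \beta]\), is therefore not zero.

To prove \((ii)\), let \(f : \Sp^p \to \tN\) be a Lipschitz representative of \(\xi\).
After a stereographic projection, which preserves the energy, Lemma~\ref{lemmaLinking} applies with
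\[
 f_g = \kappa_g \circ f, \qquad \varphi_h = (\psi_h + \psi_{hs}) \circ f, \qquad e = C \abs{Df}.
\]
It suffices to check that \(\omega_{g, h}(\xi) = 0\) when \((g, h)\) is not linked.
Let \(K \subset \Sp^p\) be a compact polyhedron with \(\{\varphi_h = 1\} \subset K \subset \{\varphi_h > 1/2\}\).
Then \(f_g\) is constant on \(K\), and \((\kappa_h, \kappa_{hs}) \circ f\) is constant outside \(K\).
Since \(p \ge 3\), the homotopy class of \(f_g : (\Sp^p, K) \to (\CP, *)\) is an element of
\[
 H^2(\Sp^p, K; \Zset) \simeq H^1(K; \Zset) = \operatorname{Hom}(H_1(K), \Zset),
\]
whose value on a loop is the degree of \(f_g\) on a spanning disk.
Loops and disks can be pushed off the pole of the projection, so this element vanishes.
A homotopy from \(f_g\) to \(*\) relative to \(K\) then deforms \((\kappa_g, \kappa_h, \kappa_{hs}) \circ f\) within \(\CP \vee Y\) to a map into \(Y\).
\end{proof}

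The growth of \(\Gamma\) allows one to use distinct labels without increasing the order of magnitude of the Lipschitz constant.
Since \(\Gamma\) is not virtually nilpotent, Gromov's theorem in the form of \cite{DriesWilkie} states that the number \(b(r)\) of elements of word length at most \(r\) satisfies
\begin{equation}
\label{eqGrowth}
 \lim_{r \to \infty} b(r)/r^A = +\infty \quad \text{for every \(A > 0\).}
\end{equation}
Observe also that if \(D, D' \subset \Gamma\) are finite and \(b(r) > \# D \cdot \# D'\), then some \(\gamma\) of length at most \(r\) satisfies \(\gamma D \cap D' = \emptyset\).
We fix a point \(o \in \tN\).

\begin{lemma}
\label{lemmaLabels}
Let \(d \ge 2\) and \(\eta \in \pi_d(\tN)\).
There exists \(C > 0\) such that, for every \(i \in \Nset\), there are a set \(H_i \subset \Gamma\) of \(2^{di}\) elements and a \(C 2^i\)-Lipschitz map \(f_i : [0, 1]^d \to \tN\) with the following properties: the sets \(\{h, hs\}\), \(h \in H_i\), are pairwise disjoint, \(f_i = o\) on the boundary, and \(f_i\) represents \(\sum_{h \in H_i} h \eta\).
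\end{lemma}

\begin{proof}
We construct uniformly Lipschitz maps on cubes of side \(L_i\), where \(L_0 = 1\) and \(L_{i + 1} = 2(L_i + 2 \cdot 2^{i/2})\).
As \(L_i \le C 2^i\), the conclusion follows by scaling.
We start with \(H_0 = \{1\}\) and a representative of \(\eta\).
By \eqref{eqGrowth} and the observation above, there exist \(\gamma_1, \dotsc, \gamma_{2^d} \in \Gamma\) of length at most \(C 2^{i/2}\), with \(C\) independent of \(i\), such that the sets \(\gamma_t (H_i \cup H_i s)\) are pairwise disjoint.
We take \(H_{i + 1} = \bigcup_t \gamma_t H_i\) and divide the cube of side \(L_{i + 1}\) into \(2^d\) equal cubes.
In the middle of the \(t\)th one we put \(\gamma_t f_i\).
In the remaining collar, of width \(2^{i/2}\), we follow a geodesic from \(\gamma_t o\) to \(o\) as a function of the distance to the inner cube.
The Lipschitz constant in the collar is bounded independently of \(i\).
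\end{proof}

\begin{proof}[Proof of Theorem~\ref{theoremGrowth}]
Let \(k \ge 1\).
We take \(r_j = \lambda^j\) for \(j \in \{1, \dotsc, k\}\), where the integer \(\lambda \ge 4\) will be chosen in terms of \(k\), and we set \(L = 2 r_k\) and
\[
 Q = [0, L]^2 \times [0, L]^{p - 1}.
\]
We then take \(w = 2^i\) very large, and apply Lemma~\ref{lemmaLabels} to \(\alpha\) with \(d = 2\) and to \(\beta_1\) with \(d = p - 1\).
By \eqref{eqGrowth}, the two sets so obtained have translates by elements of length at most \(w\), denoted by \(I_{\sigma'}\) and \(J_{\sigma''}\), which are indexed by the unit cubes \(\sigma' \subset [0, L]^2\) and \(\sigma'' \subset [0, L]^{p - 1}\) of the integer grids, are pairwise disjoint, and have admissible unions \(I\) and \(J\).
Adding one more collar in each unit cube, we get \(Cw\)-Lipschitz maps
\[
 f' : [0, L]^2 \to \tN \quad \text{and} \quad f'' : [0, L]^{p - 1} \to \tN,
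\]
which equal \(o\) on the boundaries of the unit cubes, and represent \(\sum_{g \in I_{\sigma'}} g \alpha\) on \(\sigma'\) and \(\sum_{h \in J_{\sigma''}} \beta_h\) on \(\sigma''\).
Here \(\# I_{\sigma'} = w^2\), \(\# J_{\sigma''} = w^{p - 1}\), and \(C\) does not depend on \(k\).

On the boundary of each cube \(\sigma' \times \sigma''\), we define
\[
 u(x', x'') =
 \begin{cases}
  f'(x') & \text{if \(x'' \in \partial \sigma''\),}\\
  f''(x'') & \text{if \(x' \in \partial \sigma'\),}
 \end{cases}
\]
and we extend \(u\) homogeneously from the center of the cube.
Then \(u \in \mathcal{R}(Q)\) and
\begin{equation}
\label{eqEnergyGrowth}
 E(u) \le C w^p L^{p + 1}.
\end{equation}
By the definition and the bilinearity of the Whitehead product, the class of \(u\) on \(\partial(\sigma' \times \sigma'')\) is the sum of the classes \([g \alpha, \beta_h]\) over \(I_{\sigma'} \times J_{\sigma''}\).

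Let \(\mathcal{Q}_j\) be the tiling of \(Q\) by cubes \(R\) with \(r(R) = r_j\), and let
\[
 A_j = 4^{-p - 1} (w r_j)^p \quad \text{and} \quad V_R(\xi) = \min \Bigl\{\frac{\mathcal{L}(\xi)}{w r_j}, A_j\Bigr\}.
\]
A box adapted to \(R\) contains at least \((r_j/4)^{p + 1}\) singular points.
Assumption \((iii)\) of Proposition~\ref{propositionLower} thus follows from Lemma~\ref{lemmaWhitehead}\((i)\).
By Lemma~\ref{lemmaWhitehead}\((ii)\), we have
\[
 V_R(\xi) \le C_0 \norm{\xi} \min \Bigl\{\frac{\norm{\xi}^{1/p}}{w r_j}, 1\Bigr\}
\]
for some \(C_0\) independent of \(k\).
Hence assumptions \((i)\) and \((ii)\) hold with \(a_j = (w r_j/(C_0 k))^p\).
The condition \(k A_i \le a_j\) for \(i < j\) is satisfied if \(\lambda \ge C_0 k^2\), regardless of \(w\).
Since \(\mathcal{Q}_j\) has \((L/2r_j)^{p + 1}\) elements, Proposition~\ref{propositionLower} gives
\[
 \Erel(u) + E(u) \ge c \, k \, w^p L^{p + 1}.
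\]
As \(k\) is arbitrary, we conclude by \eqref{eqEnergyGrowth} and Lemma~\ref{lemmaUniform}.
\end{proof}

\begin{remark}
\label{remarkHopf}
The same computation shows that \(p = 3\) is exceptional when \(N\) is finitely covered by \(\Sp^2 \times \Sp^1\), which is in substance Bethuel's theorem.
We take \(w = 1\) and periodic maps \(f'\) and \(f''\) that represent a generator of \(\pi_2(\tN)\) on each unit square, and we let \(\mathcal{L}\) be the absolute value of the Hopf invariant of the projection onto \(\Sp^2\).
All the singularities have the same invariant \(\pm 2\), and the estimate \(\mathcal{L}(\xi) \le C \norm{\xi}^{4/3}\) is due to Rivi\`ere \cite{Riviere}.
\end{remark}

\section{Counterexample for the Dirichlet energy}
\label{sectionDirichlet}

In this section \(p = 2\), and we prove the following

\begin{proposition}
\label{propositionTorusBundle}
If \(N\) is finitely covered by \(M \mathbin{\#} N'\), where \(M\) is a torus bundle over the circle and the closed three-dimensional manifold \(N'\) is not simply connected, then \(p = 2\) is exceptional for \(N\) in every dimension \(m \ge 3\).
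\end{proposition}

After passing to a further finite covering, we may assume that the monodromy of \(M\) has positive eigenvalues.
It is then conjugate over \(\Rset\) to \(e^{\tau B}\), where \(\tau > 0\) and \(B\) is one of the matrices
\[
 \begin{pmatrix} 0 & 0\\ 0 & 0 \end{pmatrix}, \qquad
 \begin{pmatrix} 0 & 0\\ 1 & 0 \end{pmatrix}, \qquad
 \begin{pmatrix} 1 & 0\\ 0 & -1 \end{pmatrix}.
\]
Let \(G\) be \(\Rset^2 \times \Rset\) with the group law \((y, z)(y', z') = (y + e^{zB} y', z + z')\) and the left-invariant metric \(\abs{e^{-zB} dy}^2 + dz^2\), whose volume is the Lebesgue measure.
Then \(M = \Gamma \backslash G\), where \(\Gamma = \Gamma_0 \times \tau \Zset\) and \(\Gamma_0 \subset \Rset^2\) is a lattice invariant under \(e^{\tau B}\).
We call the first coordinate of an element of \(\Gamma\) its \emph{column}, and the second one its \emph{level}.

Let \(\mathcal{B} \subset G\) be a lifting of the open ball removed from \(M\) in the connected sum.
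The manifold \(\tN\) contains \(G^\circ = G \setminus \Gamma \mathcal{B}\), with an equivalent metric.

\begin{lemma}
\label{lemmaWinding}
There is a homomorphism \(\xi \mapsto s_\xi\) from \(\pi_2(\tN)\) to the group of finitely supported functions \(\Gamma \to \Zset\) such that
\begin{enumerate}
\item[\((i)\)] if \(f : \Sp^2 \to G^\circ\), then \(s_{[f]}(\gamma)\) is the winding number of \(f\) around the points of \(\gamma \mathcal{B}\),
\item[\((ii)\)] the support of \(s_\xi\) meets at most \(C_0 \norm{\xi}\) columns and at most \(C_0 \norm{\xi}\) levels, for some constant \(C_0\).
\end{enumerate}
\end{lemma}

\begin{proof}
Let \(W\) be the closure of the component of \(\tN \setminus G^\circ\) which is attached along \(\partial \mathcal{B}\).
Since \(N'\) is not simply connected, \(W\) contains another copy of \(G^\circ\).
We can thus find a properly embedded ray in \(W\) that starts from \(\partial \mathcal{B}\) and eventually follows a lifting of a closed curve.
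The Pontryagin map of an eventually periodic tube around this ray is a Lipschitz map \(W \to \Sp^2\) of degree \(\pm 1\) on \(\partial \mathcal{B}\).
After a modification in a collar, it gives a retraction of \(W\) onto \(\partial \mathcal{B}\).
Translating it by \(\Gamma\), we get a Lipschitz retraction \(\varrho : \tN \to G^\circ\).
We define \(s_{[f]}(\gamma)\) as the winding number of \(\varrho \circ f\) around \(\gamma \mathcal{B}\).

Given \(\gamma_0 \in \Gamma \setminus \{1\}\), let \(\omega\) be a compactly supported closed \(2\)-form on \(G^\circ\) dual to an arc from \(\partial \mathcal{B}\) to \(\gamma_0 \partial \mathcal{B}\).
Up to a sign, \(s_{[f]}(\gamma \gamma_0) - s_{[f]}(\gamma)\) is the integral over \(\varrho \circ f\) of the translate of \(\omega\) by \(\gamma\).
The supports of these translates have bounded overlap, and therefore
\[
 \sum_{\gamma \in \Gamma} \abs{s_\xi(\gamma \gamma_0) - s_\xi(\gamma)} \le C \norm{\xi}.
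\]
The right multiplication by \(\gamma_0 = (0, \tau)\) preserves each column and has infinite orbits.
Hence each column that meets the support contributes at least \(1\) to this sum.
For the levels, we argue in the same way with \(\gamma_0 = (y_0, 0)\), where \(y_0 \in \Gamma_0 \setminus \{0\}\).
\end{proof}

We write the points of \(\Rset^3\) as \(X = (x, t) \in \Rset^2 \times \Rset\), and we start from the map \(U_0(x, t) = (x, 0) \in G\).
A map \(U'\) is a \emph{copy} of \(U : [-r, r]^3 \to G\) on a cube \(R\) of center \(X_R\) if, for some \(g \in G\),
\[
 U'(X) = g \, U\Bigl(\frac{r}{r(R)} (X - X_R)\Bigr) \quad \text{on \(R\).}
\]
The energy of this copy is \(r(R) E(U)/r\).
The next lemma adds one scale of oscillation to a given map at almost no cost.
We denote by \(d\) the diameter of \(M\).

\begin{lemma}
\label{lemmaOscillation}
Let \(\epsilon > 0\) and let \(U : [-r, r]^3 \to G\) be a Lipschitz map equal to \(U_0\) on the boundary.
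For every sufficiently large \(h\), there exist a cube \(R' = [-r', r']^3\) and a Lipschitz map \(U' : R' \to G\), equal to \(U_0\) on the boundary, with the following properties.
\begin{enumerate}
\item[\((i)\)] There are cubes \(R \subset R'\) with disjoint interiors on which \(U'\) is a copy of \(U\), outside which the energy of \(U'\) is at most \(\epsilon r'^3\), and such that
\[
 (1 - \epsilon) r'^3 \le \sum_R r^2 \, r(R) \le (1 + \epsilon) r'^3.
\]
\item[\((ii)\)] There is a set \(\Omega \subset \Rset^2 \times [-h, h]\) of volume at least \(h r'^2/150\) such that, for every box \(P\) with \(\frac{1}{4} R' \subset P \subset \frac{1}{2} R'\), the map \(U' \vert_{\partial P}\) has a nonzero winding number around every point at distance at most \(d\) from \(\Omega\).
\end{enumerate}
\end{lemma}

\begin{proof}
We can write \(U(X) = U_0(X) (y'(X), z'(X))\) with \(\abs{y'} \le D\) and \(\abs{z'} \le D\) for some \(D\).
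Let \(h > \max\{4D, 12 d\}\).
We shall take a period \(\rho\) large in terms of \(h\), \(U\) and \(\epsilon\), and then \(r'\) large in terms of all these data.

For the first two matrices \(B\), set \(\lambda_\pm = 1\) and \(\mu = 1/2\).
For the third one, set \(\lambda_\pm = e^{\pm h}\) and \(\mu = 1/(1 + e^{2h})\).
In all cases, the matrices \(F_\pm = \lambda_\pm e^{\pm hB}\) satisfy
\[
 F_\pm e_2 = e_2, \qquad \mu F_+ + (1 - \mu) F_- = \mathrm{Id}, \qquad \mu \lambda_+^2 + (1 - \mu) \lambda_-^2 = 1.
\]
Let \(\Sigma_+\) and \(\Sigma_-\) be the sets of points \(x \in \Rset^2\) such that \(x_1\) belongs, modulo \(\rho\), to \((0, \mu \rho)\) and to \((\mu \rho, \rho)\), respectively.
By the first two identities, there is a bi-Lipschitz homeomorphism \(\Phi\) of \(\Rset^2\) with \(D\Phi = F_\pm\) on \(\Sigma_\pm\), such that \(\Phi(x) - x\) is a \(\rho\)-periodic function of \(x_1\).
Let \(\zeta(x) = \pm h \min\{1, \dist(x, \partial \Sigma_\pm)\}\) on \(\overline{\Sigma_\pm}\).
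We set
\[
 P_+ = [-r'/2, r'/2]^2 \times [r'/4, r'/2], \qquad \theta(X) = (1 - \dist(X, P_+))_+,
\]
and
\[
 \Psi(X) = \bigl(x + \theta(X) (\Phi(x) - x), \; \theta(X) \zeta(x)\bigr) \in G.
\]
We have \(\abs{D\Psi} \le C(h, \rho)\) everywhere and \(\abs{D\Psi} \le C(h)\) in \(P_+\).

In the region where \(\theta = 0\), and in each slab of \(P_+\) where \(\zeta = \pm h\), the group law gives
\[
 \Psi(X) = \Psi(X') \, U_0(\lambda (X - X'))
\]
for any two points \(X\) and \(X'\), with \(\lambda = 1\) in the first case and \(\lambda = \lambda_\pm\) in the second one.
We pack these regions with cubes \(R\) such that \(r(R) = r/\lambda\).
We define \(U'(X) = \Psi(X_R) \, U(\lambda (X - X_R))\) on each of them, and \(U' = \Psi\) elsewhere.
This map is Lipschitz since \(U = U_0\) on the boundary.

The packing can be done so as to leave out a volume at most \(C(h, r) r'^3/\rho + C(h, r, \rho) r'^2\) in \(P_+\), and at most \(C(r) r'^2\) in \(R' \setminus P_+\).
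The energy of \(U'\) on the remaining set is then at most \(\epsilon r'^3\).
Moreover, \(r^2 r(R) = \frac{1}{8} \lambda^2 \abs{R}\), and the mean of \(\lambda^2\) over a period is \(1\) by the third identity.
This proves \((i)\).

Let \(\Omega\) be the set of points \((y, z)\) such that \(\abs{y}_\infty \le r'/10\) and, for one of the two signs,
\[
 \dist\bigl(y, \Rset^2 \setminus \Phi(\Sigma_\pm)\bigr) \ge \sqrt{\rho} \quad \text{and} \quad h/3 \le \pm z \le 2h/3.
\]
The sets \(\Phi(\Sigma_\pm)\) consist of parallel strips of width at least \(c(h) \rho\) which fill the plane, so \(\Omega\) has the required volume.
A point \((y, z)\) at distance at most \(d\) from \(\Omega\) in \(G\) satisfies
\[
 \abs{y}_\infty \le r'/8, \qquad \dist\bigl(y, \Rset^2 \setminus \Phi(\Sigma_\pm)\bigr) \ge \sqrt{\rho}/2, \qquad h/4 \le \pm z \le 3h/4.
\]
With the same sign, we compare \(U'\) to the map \(\Psi_\pm(x, t) = (\Phi(x), \pm h \chi(t))\), where \(\chi\) increases linearly from \(0\) to \(1\) on \([-r'/4, r'/4]\) and is constant on either side.
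The winding number of \(\Psi_\pm \vert_{\partial P}\) around \((y, z)\) is \(1\) or \(-1\).

It remains to check that the affine homotopy between \(U'\) and \(\Psi_\pm\) avoids \((y, z)\) on \(\partial P\).
By the choice of \(D\), the horizontal coordinates of \(U'\) and \(\Psi\) differ by at most \(C(h) D\), and their vertical coordinates by at most \(D\).
On the lateral faces of \(P\), the horizontal coordinate of the homotopy stays at a distance independent of \(r'\) from \(x\), and \(\abs{x}_\infty \ge r'/4\).
On the bottom face, its vertical coordinate stays in \([-D, D]\).
On the top face, which lies in \(P_+\), its horizontal coordinate can equal \(y\) only if \(\abs{\Phi(x) - y} \le C(h) D\).
Since \(\rho\) is large, we then have \(\zeta(x) = \pm h\), and the vertical coordinate is within \(D\) of \(\pm h\).
As \(D < h/4\), this proves \((ii)\).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propositionTorusBundle}]
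Let \(k \ge 1\) and \(\epsilon = 1/(2k)\).
Starting from \(U_0\) on \([-1, 1]^3\), we apply Lemma~\ref{lemmaOscillation} \(k\) times.
We get maps \(U_j : [-r_j, r_j]^3 \to G\) and sets \(\Omega_j\), where each height \(h_j \ge \tau\) can be taken as large as we wish in terms of the previous steps.
By \((i)\), we have
\[
 \frac{E(U_j)}{r_j^3} \le (1 + \epsilon) \frac{E(U_{j - 1})}{r_{j - 1}^3} + \epsilon,
\]
and so \(E(U_k) \le C r_k^3\), with \(C\) independent of \(k\).
By iteration, we also obtain for each \(j\) a family \(\mathcal{Q}_j\) of cubes with disjoint interiors on which \(U_k\) is a copy of \(U_j\), and such that
\begin{equation}
\label{eqWeights}
 \sum_{R \in \mathcal{Q}_j} r_j^2 \, r(R) \ge (1 - \epsilon)^{k - j} r_k^3 \ge r_k^3/2.
\end{equation}

We next use the averaging argument of Hardt and Lin \cite{HardtLin}.
We identify \(\mathcal{B}\) with a Euclidean ball.
For \(a \in \frac{1}{2} \mathcal{B}\), let \(\Pi_a : G \setminus \Gamma a \to G^\circ\) be the equivariant retraction which is the radial projection from \(a\) in \(\mathcal{B}\).
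Since \(\abs{y - a}^{-2}\) is locally integrable in dimension \(3\), the mean of \(E(\Pi_a \circ U_k)\) with respect to \(a\) is at most \(C E(U_k)\).
By the area formula, \(U_k^{-1}(\Gamma a)\) is finite for almost every \(a\).
We can thus choose \(a\) such that \(u = \Pi_a \circ U_k\) belongs to \(\mathcal{R}([-r_k, r_k]^3)\), with singular set \(U_k^{-1}(\Gamma a)\), and \(E(u) \le C r_k^3\).
On the boundary of a box that avoids this set, \(u\) and \(U_k\) have the same winding numbers around the points of \(\Gamma a\).

Let \(R \in \mathcal{Q}_j\), and let \(g \in G\) be the translation that defines the copy of \(U_j\) on \(R\).
Denote by \(\Gamma_R\) the set of \(\gamma \in \Gamma\) such that \(\dist(\gamma a, g \Omega_j) \le d\).
The Voronoi cells of these points \(\gamma a\) cover \(g \Omega_j\) and each has the volume of \(M\), so \(\# \Gamma_R \ge c h_j r_j^2\).
The set \(\Gamma_R\) meets at most \(n_j = 4 h_j/\tau\) levels.
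We define
\[
 V_R(\xi) = \frac{\#(\Gamma_R \cap \supp s_\xi)}{n_j}.
\]
This function is subadditive, and by Lemma~\ref{lemmaWinding}\((ii)\) it satisfies
\[
 V_R(\xi) \le C_0 \norm{\xi} \min \Bigl\{1, \frac{C_0 \norm{\xi}}{n_j}\Bigr\}.
\]
By Lemma~\ref{lemmaOscillation}\((ii)\), we have \(V_R([u \vert_{\partial P}]) = \# \Gamma_R/n_j \ge c' r_j^2\) for every box \(P\) adapted to \(R\).
Proposition~\ref{propositionLower} therefore applies with \(A_j = c' r_j^2\) and \(a_j = n_j/(C_0^2 k)\), provided that each \(h_j\) has been chosen so large that \(a_j \ge k A_i\) for \(i < j\).
In view of \eqref{eqWeights}, it gives
\[
 \Erel(u) + E(u) \ge c \, k \, r_k^3,
\]
and we conclude by Lemma~\ref{lemmaUniform}.
\end{proof}

\section{Construction of weak approximations}
\label{sectionPositive}

Let \(2 \le p < m\).
The maps that are smooth on \([0, 1]^m\) outside a finite union of planes of dimension \(m - p - 1\) are strongly dense in \(W^{1, p}((0, 1)^m; N)\); see \cite{Bethuel1991} and Theorem~2 in \cite{BPVS2015}.
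By a diagonal argument, \(p\) is not exceptional as soon as \(\Erel(u) \le C E(u)\) for all such maps \(u\).

We fix one of them and extend it to \(\Rset^m\) by reflections.
For \(a \in [0, 1]^m\) and \(j \in \Nset\), let \(K_j\) be the subdivision of \(a + [-1, 1]^m\) into cubes of side \(\ell_j = 2^{1 - j}\), and let \(K_j^i\) be its \(i\)-skeleton.
For almost every \(a\), the map \(u\) is Lipschitz on all the sets \(K_j^p\).
These sets are nested and simply connected, so we may regard \(u\) on them as a map into \(\tN\).
Its classes on the boundaries of the \((p + 1)\)-faces form the obstruction cocycle \(c_j \in C^{p + 1}(K_j; \pi_p(\tN))\).
We denote the coboundary by \(\cob\).
For every nonnegative function \(f\) extended by reflections, the mean of \(\int_{K_j^i} f\) with respect to \(a\) is at most \(C \ell_j^{i - m} \int_{(0, 1)^m} f\).

\begin{lemma}
\label{lemmaUpper}
Assume that for every \(J \ge 1\) there are such a point \(a\) and a cochain \(b \in C^p(K_J; \pi_p(\tN))\) with \(\cob b = c_J\) and
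\[
 \ell_J^{m - p} \Bigl(\int_{K_J^p} \abs{Du}^p + \sum_F \norm{b(F)}\Bigr) \le \Lambda.
\]
Then \(\Erel(u) \le C \Lambda\).
\end{lemma}

\begin{proof}
We add the class \(-b(F)\) to \(u\) in a very small disk of each \(p\)-face \(F\).
We get a Lipschitz map \(v : K_J^p \to \tN\) whose obstruction cocycle vanishes, and such that \(\ell_J^{m - p} \int_{K_J^p} \abs{Dv}^p\) is at most \(\Lambda\) up to an arbitrarily small error.
This map extends continuously to \(K_J^{p + 1}\), in which \(K_J^p\) is contractible.
Hence it is homotopic to a constant and has a Lipschitz extension to the whole cube, still denoted by \(v\).

As in \cite{Bethuel1991,HangLinII}, we shrink the contribution of this extension.
Let \(\Theta\) be the identity on \(K_J^p\).
On a face of dimension \(i > p\), identified with \([-1, 1]^i\), we set inductively
\[
 \Theta(x) = \min\{1, \abs{x}_\infty/\epsilon_i\} \, \Theta(x/\abs{x}_\infty).
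\]
Since \(i > p\), we have
\[
 \int_{K_J^i} \abs{D(v \circ \Theta)}^p \le C \ell_J \int_{K_J^{i - 1}} \abs{D(v \circ \Theta)}^p + o(1)
\]
as \(\epsilon_i \to 0\).
If \(\epsilon_{p + 1}, \dotsc, \epsilon_m\) are successively chosen small, then the energy of the Lipschitz map \(v \circ \Theta\) is at most \(C \Lambda + 1/J\).
Outside a set of arbitrarily small measure, its value at a point is a value of \(u\) in the same cube of \(K_J\).
As \(u\) is continuous almost everywhere, the projections of these maps converge in measure to \(u\) as \(J \to \infty\).
\end{proof}

When the group of coefficients is finite, only the support of \(b\) matters.
We control it by comparing consecutive grids, and by measuring the oscillation of \(u\) with an exponent smaller than \(p\).

\begin{proposition}
\label{propositionFinite}
If \(\pi_p(N)\) is finite, then \(p\) is not exceptional for \(N\) in any dimension.
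\end{proposition}

\begin{proof}
Let \(\epsilon_0\) be less than the convexity radius of \(\tN\).
If \(F\) is a \(p\)-face of \(K_j\) and \(u(\partial F)\) has diameter less than \(\epsilon_0\), let \(\phi_j(F)\) be the class obtained by closing \(u \vert_F\) with a geodesic cone from a point of \(u(\partial F)\).
Otherwise let \(\phi_j(F) = 0\).
We consider the cocycle \(e_j = c_j - \cob \phi_j\).
Let \(\mathsf{R} : C^*(K_{j + 1}) \to C^*(K_j)\) be dual to the subdivision, so that \(\mathsf{R} c_{j + 1} = c_j\).
A cube \(\sigma\) of \(K_j\) is \emph{good} if \(u(\sigma \cap K_{j + 1}^{p - 1})\) has diameter less than \(\epsilon_0\), and we denote by \(n_j\) the number of the other cubes.
For a good cube, all the cones lie in one convex ball, and thus
\begin{equation}
\label{eqGood}
 e_j = 0, \qquad e_{j + 1} = 0 \qquad \text{and} \qquad \phi_j = \mathsf{R} \phi_{j + 1} \qquad \text{in \(\sigma\).}
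\end{equation}

Consider the cellular map \(K_{j + 1} \to K_j\) which, in each coordinate, collapses the first half of every interval and stretches the second half.
It induces a cochain map \(\mathsf{I} : C^*(K_j) \to C^*(K_{j + 1})\), which multiplies the size of the support of a \(p\)-cochain by at most \(2^{m - p}\).
Since this map preserves the faces of \(K_j\), the acyclic carrier theorem gives \(\mathrm{Id} - \mathsf{I} \mathsf{R} = \cob \mathsf{H} + \mathsf{H} \cob\), where \(\mathsf{H} e\) depends in each face of \(K_j\) only on the values of \(e\) in that face.
Therefore
\[
 e_{j + 1} = \mathsf{I} e_j + \cob \psi_j, \quad \text{where} \quad \psi_j = \mathsf{I} (\phi_j - \mathsf{R} \phi_{j + 1}) + \mathsf{H} e_{j + 1}.
\]
By \eqref{eqGood}, we have \(\# \supp \psi_j \le C n_j\).
As \(K_0\) is a single cube, we also have \(e_0 = \cob \psi_{-1}\) with \(\# \supp \psi_{-1} \le C n_0\).
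The cochain \(b = \phi_J + \sum_{j = -1}^{J - 1} \mathsf{I}^{J - 1 - j} \psi_j\) thus satisfies \(\cob b = c_J\) and
\begin{equation}
\label{eqSupport}
 \ell_J^{m - p} \, \# \supp b \le \ell_J^{m - p} \, \# \supp \phi_J + C \sum_{j = 0}^{J - 1} \ell_j^{m - p} n_j.
\end{equation}

If \(\phi_J(F) \ne 0\), then \(\int_F \abs{Du}^p + \ell_J \int_{\partial F} \abs{Du}^p \ge c\).
Hence the mean with respect to \(a\) of the first term on the right-hand side of \eqref{eqSupport} is at most \(C E(u)\).
Let \(q = p - 1/2\).
If a cube \(\sigma\) of \(K_j\) is not good, then the Morrey inequality gives
\[
 \ell_j^{q - p + 1} \int_{\sigma \cap K_{j + 1}^{p - 1}} \abs{Du}^q \ge c.
\]
For a small constant \(c_1 > 0\), this remains true with \(c/2\) if we only integrate over \(\{\abs{Du} > c_1/\ell_j\}\).
Since \(q < p\), the mean of the sum in \eqref{eqSupport} is then bounded by
\[
 C \int_{(0, 1)^m} \abs{Du}^q \sum_{\ell_j > c_1/\abs{Du}} \ell_j^{q - p} \le C E(u).
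\]
The function \(\norm{\cdot}\) is bounded on the finite group \(\pi_p(\tN)\), so Lemma~\ref{lemmaUpper} applies with \(\Lambda = C E(u)\).
\end{proof}

The second situation is the one where homotopy classes are computed by degrees.

\begin{proposition}
\label{propositionDegrees}
Assume that there are uniformly Lipschitz maps \(\kappa_i : \tN \to \Sp^p\) and classes \(\sigma_i \in \pi_p(\tN)\) such that the sets \(\{\kappa_i \ne *\}\) form a locally finite family of bounded overlap, \(\sup_i \norm{\sigma_i} < \infty\), and
\begin{equation}
\label{eqDecomposition}
 [f] = \sum_i \deg(\kappa_i \circ f) \, \sigma_i \quad \text{for every \(f : \Sp^p \to \tN\).}
\end{equation}
Then \(p\) is not exceptional for \(N\) in any dimension.
\end{proposition}

\begin{proof}
Choose \(a\) such that \(\ell_J^{m - p} \int_{K_J^p} \abs{Du}^p \le C E(u)\).
By the area formula, there exists \(y \in \Sp^p \setminus \{*\}\), outside the sets \(\kappa_i(u(K_J^{p - 1}))\), such that
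\[
 \sum_F \sum_i \abs{\deg(\kappa_i \circ u, F, y)} \le C \int_{K_J^p} \abs{Du}^p.
\]
By \eqref{eqDecomposition}, the cochain \(b(F) = \sum_i \deg(\kappa_i \circ u, F, y) \, \sigma_i\) satisfies \(\cob b = c_J\), and Lemma~\ref{lemmaUpper} applies.
\end{proof}

In dimension \(3\), such maps are provided by the tails of Block and Weinberger \cite{BlockWeinberger}.

\begin{lemma}
\label{lemmaTails}
Let \(N\) be a closed orientable three-dimensional manifold.
If the fundamental groups of \(N\) and of all its aspherical prime summands are nonamenable, then the assumptions of Proposition~\ref{propositionDegrees} hold with \(p = 2\).
\end{lemma}

\begin{proof}
Suppose that a nonamenable group \(\Gamma\) acts freely and cocompactly on a connected locally finite graph.
There exist injective maps \(f_0, f_1 : \Gamma \to \Gamma\) with disjoint images, such that the elements \(\gamma^{-1} f_i(\gamma)\) range over a finite set \cite{CGH}.
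The elements \(f_1^j(f_0(\gamma))\), for \(j \in \Nset\) and \(\gamma \in \Gamma\), are then all distinct.
Following these sequences along an orbit, we obtain infinite paths, one from each vertex, which altogether use each edge a bounded number of times.
We call them \emph{tails}.

By the prime decomposition, finitely many disjoint spheres cut \(N\) into pieces that become irreducible once they are capped off with balls.
Each capped piece either has a finite fundamental group or is an aspherical prime summand.
The liftings \(S\) of these spheres cut \(\tN\) into pieces \(P\), which are the universal coverings of the pieces of \(N\).
By the Mayer--Vietoris sequence, the classes \([S]\) generate \(H_2(\tN) = \pi_2(\tN)\), and their norms are bounded.
We lift a triangulation of \(N\) that contains the spheres, and work in its dual graph.
We choose a system of tails in \(\tN\), and a system of tails inside each noncompact piece, with a common bound on the multiplicities.

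Each sphere \(S\) separates two pieces \(P^-(S)\) and \(P^+(S)\), and we orient it accordingly.
Take a dual edge that crosses \(S\) from \(P^-(S)\) to \(P^+(S)\), and prolong it at both ends as follows.
In a noncompact piece, we follow a tail inside that piece.
In a compact piece \(P\), we follow a simple path in \(P\) to a vertex that depends only on \(P\), and then the tail \(\rho_P\) in \(\tN\) issued from that vertex.
We obtain locally finite \(1\)-cycles \(\gamma_S\), which altogether use each edge a bounded number of times.

Given a sphere \(S_0\), let \(n_P\) be its intersection number with \(\rho_P\) if \(P\) is compact, and let \(n_P = 0\) otherwise.
Only finitely many of these numbers are not zero, and
\[
 \sum_S (S_0 \cdot \gamma_S) [S] = [S_0] + \sum_S \bigl(n_{P^+(S)} - n_{P^-(S)}\bigr) [S] = [S_0] - \sum_{P \text{ compact}} n_P [\partial P] = [S_0].
\]
By linearity, \(\xi = \sum_S (\xi \cdot \gamma_S) [S]\) for every \(\xi \in \pi_2(\tN)\).

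Finally, \(\gamma_S\) is dual to a simplicial \(2\)-cocycle.
Since \(\tN\) has dimension \(3\), there is a map \(\kappa_S : \tN \to \Sp^2\) which equals \(*\) on the edges, whose degrees on the triangles are given by this cocycle, and which equals \(*\) on the simplices where the cocycle vanishes.
Only finitely many configurations occur on a simplex, so these maps can be taken uniformly Lipschitz.
They satisfy \eqref{eqDecomposition} with \(\sigma_S = [S]\).
\end{proof}

\section{Proof of the main result}

Besides the prime decomposition, we use the following consequences of the sphere theorem and of the geometrization theorem; see \cite{AFW}.
Let \(N\) be a closed orientable three-dimensional manifold.
\begin{enumerate}
\item[\((a)\)] If \(\pi_2(N)\) is trivial, then \(\tN\) is contractible or diffeomorphic to \(\Sp^3\).
\item[\((b)\)] If \(\pi_2(N)\) is not trivial, then either \(N\) is finitely covered by \(\Sp^2 \times \Sp^1\), or \(N = N_1 \mathbin{\#} N_2\) with \(\# \pi_1(N_1) \ge 3\) and \(\# \pi_1(N_2) \ge 2\).
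\item[\((c)\)] The group \(\pi_1(N)\) is residually finite.
\item[\((d)\)] If \(N\) is aspherical and \(\pi_1(N)\) is amenable, then \(N\) is finitely covered by a torus bundle over the circle.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{theoremMain}]
By Theorem~\ref{theoremHajlasz}, the exponent \(p = 1\) is never exceptional, so we assume that \(p \ge 2\).
The assumptions of Theorem~\ref{theoremGrowth}, of Remark~\ref{remarkHopf} and of Propositions~\ref{propositionTorusBundle}, \ref{propositionFinite} and~\ref{propositionDegrees} hold for \(N\) as soon as they hold for a finite covering of \(N\).
The conditions in the theorem are invariant under finite coverings.
We may thus argue with \(N\) orientable.

Suppose first that \(\pi_2(N)\) is trivial.
By \((a)\) and Serre's finiteness theorem, \(\pi_p(N)\) is finite unless \(\tN = \Sp^3\) and \(p = 3\).
In the latter case, Proposition~\ref{propositionDegrees} applies with the identity map.
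In all other cases, Proposition~\ref{propositionFinite} applies.
Hence no exponent is exceptional.

Suppose next that \(N\) is finitely covered by \(\Sp^2 \times \Sp^1\); then \((i)\) and \((iii)\) fail.
The exponent \(p = 2\) is not exceptional, by Proposition~\ref{propositionDegrees} applied to the projection of \(\tN = \Sp^2 \times \Rset\) onto \(\Sp^2\).
Neither is any \(p \ge 4\), since \(\pi_p(\Sp^2)\) is finite.
The exponent \(p = 3\) is exceptional by Remark~\ref{remarkHopf}.

In the remaining case, we write \(N = N_1 \mathbin{\#} N_2\) as in \((b)\).
By \((c)\), the groups \(\pi_1(N_1)\) and \(\pi_1(N_2)\) have finite quotients of orders \(n_1 \ge 3\) and \(n_2 \ge 2\).
In the covering of \(N\) associated with their direct product, \(n_1 n_2\) liftings of the separating sphere bound \(n_1 + n_2\) pieces.
The dual graph of this decomposition has first Betti number \((n_1 - 1)(n_2 - 1) \ge 2\), and this number is at least \(3\) for a double covering of the graph.
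Hence a finite covering of \(N\) contains three disjoint spheres with connected complement, and has therefore three summands \(\Sp^2 \times \Sp^1\).
It is of the form \(M \mathbin{\#} (\Sp^2 \times \Sp^1)\), where \(\pi_1(M)\) contains a free group of rank \(2\).
By Theorem~\ref{theoremGrowth}, every \(p \ge 3\) is exceptional.

We are left with \(p = 2\) in this last case.
If the condition in \((i)\) holds, then the sum of the other summands is not simply connected, since \(\pi_2(N)\) is not trivial.
Thus \(p = 2\) is exceptional by Proposition~\ref{propositionTorusBundle}.
If it fails, then by \((d)\) no aspherical prime summand of \(N\) has an amenable fundamental group, because a finite covering of a summand is a summand of a finite covering of \(N\).
The group \(\pi_1(N)\) contains a free group of rank \(2\) and is not amenable either.
By Lemma~\ref{lemmaTails} and Proposition~\ref{propositionDegrees}, the exponent \(p = 2\) is not exceptional.
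\end{proof}

\begin{remark}
The assumption on \(\pi_1(M)\) in Theorem~\ref{theoremGrowth} cannot be dropped: by Proposition~\ref{propositionFinite}, the manifold \(\Sp^2 \times \Sp^{n - 2}\) has only finitely many exceptional exponents.
We do not know whether an infinite virtually nilpotent group suffices when \(n \ge 4\).
More generally, the determination of the exceptional exponents of an arbitrary closed manifold of dimension at least \(4\) remains open.
\end{remark}

\end{document}
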